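\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{nosep}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{question}{Question}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\N}{\mathbb N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Tree}{\mathcal T}
\newcommand{\HT}{\mathcal{HT}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
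\newcommand{\Per}{\mathrm{Per}}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On the space of subgroups of highly transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the infinite symmetric group, and more generally the automorphism group of any free homogeneous structure, contains a dense $2$-generated simple subgroup all of whose non-cyclic subgroups are open. Every action of this subgroup without cyclic stabilizers extends to the ambient Polish group. In particular, there is a Noetherian highly transitive group whose space of subgroups is a convergent sequence. We go on to prescribe the space of subgroups of a highly transitive simple group, and obtain every nonzero countable Cantor--Bendixson rank. At the other extreme, we construct simple Kazhdan groups whose generic transitive action is highly transitive.
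\end{abstract}

{\small\noindent\textbf{MSC-classification:} 20B22; 20B27; 20E15; 20F06; 20F67; 37B05.}

\tableofcontents

\section{Introduction}

To know all transitive actions of a countable group $\Gamma$ is to know its compact space of subgroups $\Sub(\Gamma)\subseteq\{0,1\}^\Gamma$, together with the action by conjugation. The first invariants of this space are its Cantor--Bendixson rank and its \textbf{perfect kernel}, the largest closed subset without isolated points.

An action on an infinite set is \textbf{highly transitive} if it is $k$-transitive for all $k$, that is, if its image is dense in the symmetric group. Faithful actions of this kind exist for non-abelian free groups \cite{McD,Dix}, for acylindrically hyperbolic groups with trivial finite radical \cite{HO}, and for many groups acting on trees \cite{FLMMS}. They are found by perturbing an action infinitely many times, often through a Baire category argument. Gaboriau, Le Ma\^itre and Stalder \cite{GLMS} studied the set $\HT(\Gamma)$ of point stabilizers of highly transitive actions. They located it in the perfect kernel of Baumslag--Solitar groups, and asked for which groups it is dense among the subgroups of infinite index.

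All these groups have a continuum of subgroups. So do the groups whose highly transitive actions have been classified: those containing the finitary alternating group, and the groups of dynamical origin treated by Le Boudec and Matte Bon \cite{LBMB}. This suggests a more basic problem.

\begin{question}
What does the existence of a faithful highly transitive action impose on $\Sub(\Gamma)$, and how can $\HT(\Gamma)$ sit inside this space?
\end{question}

A dense subgroup of $\Sym(\N)$ has some unavoidable subgroups: the cyclic ones, and the traces of the open subgroups of $\Sym(\N)$. Our main result is that it need not have any others. It holds for every \textbf{free homogeneous structure} (Section~\ref{sec:free}). Examples are the pure set $\N$, the random graph, generic hypergraphs, and the Henson graphs and digraphs. The trivial group counts as cyclic.

\begin{theoremintro}\label{thm:main}
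Let $M$ be a free homogeneous structure and let $G_0$ be a non-cyclic torsion-free hyperbolic group. Then $\Aut(M)$ has a dense subgroup $\Gamma$ which is a simple, torsion-free, $2$-generated quotient of $G_0$, and such that:
\begin{enumerate}[label=(\arabic*)]
\item the map $U\mapsto U\cap\Gamma$ is a bijection from the open subgroups of $\Aut(M)$ onto the non-cyclic subgroups of $\Gamma$;
\item each nontrivial element lies in only finitely many subgroups of $\Gamma$;
\item every action of $\Gamma$ on a set without cyclic stabilizers extends uniquely to a continuous action of $\Aut(M)$. This applies to every action with finitely many orbits on triples.
\end{enumerate}
\end{theoremintro}

Item (3) is a form of superrigidity: the oligomorphic actions of the finitely generated group $\Gamma$ are exactly the continuous oligomorphic actions of $\Aut(M)$. Item (2) has the following consequence for $M=\N$.

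\begin{corollaryintro}\label{cor:sym}
There is a simple Kazhdan group which has exactly one highly transitive action, all of whose subgroups are finitely generated, and whose space of subgroups is a convergent sequence together with its limit.
\end{corollaryintro}

This is the smallest space of subgroups that an infinite group can have. We know of no earlier highly transitive group that is Noetherian, or that has only countably many subgroups. Starting from this example, we can insert any zero-dimensional space into $\Sub(\Gamma)$.

\begin{theoremintro}\label{thm:space}
Let $\Omega$ be a second countable, locally compact, totally disconnected Hausdorff space with an isolated point. There is a $2$-generated simple group $\Gamma$, with exactly one highly transitive action, such that $\Sub(\Gamma)$ is homeomorphic to the one-point compactification of $\N\times\Omega$.
\end{theoremintro}

It follows that every nonzero countable ordinal is the Cantor--Bendixson rank of $\Sub(\Gamma)$ for such a group. It also follows that the countable spaces of subgroups of infinite finitely generated simple groups are exactly the ordinals $\omega^\alpha+1$ with $1\leq\alpha<\omega_1$ (Corollary~\ref{cor:ordinals}).

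Our last result concerns the question of \cite{GLMS}. The groups with generic high transitivity mentioned there are free products. We do not characterize this class, but we show that it contains simple groups with property (T). An action on a perfect space is \textbf{highly topologically transitive} if all its finite diagonal powers are topologically transitive.

\begin{theoremintro}\label{thm:generic}
Every infinite torsion-free hyperbolic Kazhdan group has an infinite simple quotient $\Gamma$ whose proper subgroups form a Cantor set. The set $\HT(\Gamma)$ is a dense $G_\delta$ in this Cantor set, and the action by conjugation on it is highly topologically transitive.
\end{theoremintro}

The table compares the three families.
\begin{center}
\begin{tabular}{|c||c|c|}\hline
 & \emph{Perfect kernel} & $\HT(\Gamma)$\\ \hline\hline
Corollary~\ref{cor:sym} & empty & one conjugacy class\\ \hline
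Theorem~\ref{thm:space} & determined by $\Omega$ & one conjugacy class\\ \hline
Theorem~\ref{thm:generic} & all proper subgroups & dense $G_\delta$\\ \hline
\end{tabular}
\end{center}

Theorem~\ref{thm:main} belongs to the line of Olshanskii's Tarski monsters \cite{Ols}, whose proper subgroups are all cyclic. Ershov and Jaikin-Zapirain \cite{EJ} found a profinite counterpart, in which every finitely generated subgroup is finite or of finite index. Obraztsov \cite{Obr} built monsters with a controlled subgroup lattice, and the forest used for Theorem~\ref{thm:space} is in that spirit. The difficulty here is that the subgroups we keep are far from malnormal, since any finitely many of them meet nontrivially.

Our groups are direct limits of hyperbolic groups acting with quasi-convex stabilizers, and we alternate two operations. The first adds a free generator extending a partial isomorphism. It comes from \cite{HO} and from the free globalizations of \cite{FLMMS}. The second is a small cancellation quotient. Minasyan \cite{Min} showed how to make such quotients injective on given quasi-convex subgroups, but this cannot control the subgroups of a stabilizer. We therefore place the relator inside the stabilizers, as in the fillings of Agol, Groves and Manning \cite{AGM}. The main technical result, Proposition~\ref{prop:fill}, says that this creates no new periodic points and no forbidden configurations. Its lifting arguments are related to those of \cite{GM}. We derive them directly from Olshanskii's version of Greendlinger's lemma.

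\section{General results on dense subgroups}

Groups act on the left. We write $C(g)$ for the centralizer of $g$, and $G_{(A)}$ and $G_{\{A\}}$ for the pointwise and setwise stabilizers of $A$. For a subgroup $\Lambda$, the set $\Per(\Lambda)$ consists of the points with finite $\Lambda$-orbit. The points of $\Per(g)=\Per(\la g\ra)$ are the \textbf{periodic points} of $g$.

\subsection{Groups of cyclic type}

A group is \textbf{of cyclic type} if it is torsion-free and $C(g)$ is cyclic for all $g\neq1$. Torsion-free hyperbolic groups are examples. In such a group, two nontrivial elements commute if and only if they have a common nontrivial power. They then have the same centralizer and the same periodic points.

Moreover, $C(g)$ is malnormal for $g\neq 1$. Indeed, if $hC(g)h\inv$ meets $C(g)$ nontrivially, the two groups coincide. Then $h^2$ commutes with $g$, and hence so does $h$.

\begin{lemma}\label{lem:pair}
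Let a group of cyclic type act on a set so that $\Per(g)$ is finite for all $g\neq1$. Let $\Lambda$ be a non-cyclic subgroup and $a\in\Lambda\smallsetminus\{1\}$. Then some $b\in\Lambda\smallsetminus C(a)$ satisfies $\Per(a)\cap\Per(b)=\Per(\Lambda)$.
\end{lemma}

\begin{proof}
Let $A=\Per(a)\smallsetminus\Per(\Lambda)$. If $A$ is empty, any $b\in\Lambda\smallsetminus C(a)$ works. Otherwise we use Neumann's lemma \cite[Lemma~2.3]{Neu}: a finite set of points with infinite orbits can be moved off any given finite set. It gives $k\in\Lambda$ with $kA\cap\Per(a)=\emptyset$. Put $b=kak\inv$, so that $\Per(b)=\Per(\Lambda)\cup kA$. This set differs from $\Per(a)$, so $a$ and $b$ do not commute.
\end{proof}

\subsection{Free homogeneous structures}\label{sec:free}

Fix a countable relational language. A \textbf{hyperedge} of a structure is a pair consisting of a relation symbol and a tuple that satisfies it. Substructures and embeddings are always induced. We write $x\sim x'$ if $x=x'$ or if both occur in one hyperedge. A \textbf{clique} is a nonempty finite set of pairwise $\sim$-related points. The \textbf{free amalgam} of two structures over a common substructure is their union, with no hyperedges other than theirs.

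Let $\Fc$ be a class of finite structures, not all empty, each with finitely many hyperedges. Assume that it is closed under isomorphisms, substructures and free amalgams. By Fra\"iss\'e's theorem, there is a unique countable structure $M$ whose finite substructures lie in $\Fc$ and in which every one-point extension in $\Fc$ of a finite substructure is realized. Every isomorphism between finite substructures of $M$ extends to an automorphism. We call $M$ \textbf{free homogeneous} (compare \cite{MT}). The groups $\Aut(M)_{(A)}$, with $A$ finite, form a basis of identity neighborhoods in $\Aut(M)$. We need two facts.
\begin{enumerate}[label=(F\arabic*)]
\item If all cliques of a structure are in $\Fc$, then so are all its finite substructures.
\item Let $A\subseteq B\subseteq M$ be finite. Then $\Aut(M)_{(A)}$ is non-abelian, has no finite orbit outside $A$, and contains an element $g$ with $B\cap gB=A$.
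\end{enumerate}
For (F1), argue by induction: a finite structure with two points $x\not\sim x'$ is a free amalgam of two proper substructures. For (F2), embed in $M$ a free amalgam over $A$ of many copies of $B$, or of $A\cup\{x\}$, and permute the copies.

\subsection{Tight subgroups}

\begin{definition}
A subgroup $\Gamma\leq\Aut(M)$ is \textbf{tight} if it is dense, of cyclic type, and satisfies the following conditions.
\begin{enumerate}[label=(T\arabic*)]
\item The set $\Per(\gamma)$ is finite for every $\gamma\neq1$.
\item If $\alpha,\beta\in\Gamma$ do not commute, then $\la\alpha,\beta\ra$ contains the pointwise stabilizer in $\Gamma$ of $\Per(\alpha)\cap\Per(\beta)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:tight}
A tight subgroup $\Gamma$ is simple and satisfies (1), (2) and (3) of Theorem~\ref{thm:main}. Every $2$-transitive action of $\Gamma$ is isomorphic to its action on a unique orbit in $M$.
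\end{proposition}

\begin{proof}
Let $\Lambda\leq\Gamma$ be non-cyclic. By Lemma~\ref{lem:pair}, the set $F=\Per(\Lambda)$ is finite and
\begin{equation}\label{eq:sandwich}
\Gamma_{(F)}\leq\Lambda\leq\Gamma_{\{F\}}.
\end{equation}
Thus $\Lambda$ is open in $\Gamma$, its closure $U$ is open in $\Aut(M)$, and $\Lambda=U\cap\Gamma$. Conversely, if $U$ is an open subgroup, then $U\cap\Gamma$ is dense in $U$, hence non-abelian by (F2). This proves (1).

A nontrivial normal subgroup is not cyclic, since centralizers are proper and malnormal. Its set $F$ is finite and $\Gamma$-invariant, hence empty. So $\Gamma$ is simple by \eqref{eq:sandwich}.

Let $\gamma\neq1$. The cyclic subgroups containing $\gamma$ lie in the cyclic group $C(\gamma)$, so there are finitely many. The others satisfy \eqref{eq:sandwich} for some $F\subseteq\Per(\gamma)$, and $\Gamma_{(F)}$ has finite index in $\Gamma_{\{F\}}$. This proves (2).

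For $U$ open, the map $\Gamma/(U\cap\Gamma)\to\Aut(M)/U$ is bijective by density. This gives the extension in (3), which is unique by density. Suppose that a point $y$ of some $\Gamma$-set has cyclic stabilizer. By malnormality, some pair $(y,\gamma y)$ has trivial stabilizer. The triples $(y,\gamma y,z)$, with $z$ in the infinite set $\Gamma y$, then lie in distinct orbits. This finishes the proof of (3).

Finally, let $\Lambda$ be a point stabilizer of a $2$-transitive action, so that $\Lambda$ is maximal. It is not malnormal, because an element exchanging two points has a nontrivial square fixing both. Hence $\Lambda$ is not cyclic, and $\Lambda=\Gamma_{\{F\}}$ with $F\neq\emptyset$. If $|F|\geq2$, then (F2) gives translates of $F$ meeting $F$ in no point and in exactly one point, contradicting $2$-transitivity. So $\Lambda=\Gamma_x$ for some $x\in M$. This point is unique, since $\Per(\Gamma_x)=\{x\}$.
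\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}, given a tight quotient of $G_0$]
Take $M=\N$, and let $G_0$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. By (2), ascending chains of subgroups stabilize. The subgroups containing a given $\gamma\neq1$ form a finite open subset of $\Sub(\Gamma)$. So the infinite compact space $\Sub(\Gamma)$ has $\{1\}$ as its only non-isolated point. The remaining assertions are in Proposition~\ref{prop:tight}.
\end{proof}

The same proposition prescribes all multiply transitive actions at once. Let $(k_i)$ be a nonempty countable family in $\{2,3,\dots,\infty\}$. Let $M$ be the disjoint union of structures $M_i$, each marked by a unary predicate, where $M_i$ is the generic $(k_i+1)$-uniform hypergraph, or a pure set if $k_i=\infty$. The $2$-transitive actions of a tight subgroup of $\Aut(M)$ are then exactly the $M_i$, and $M_i$ has transitivity degree $k_i$. Special cases are the groups asked for in \cite[Questions~6.1 and~6.2]{HO}.

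\section{Background around hyperbolic groups}

In this section $G$ is a torsion-free hyperbolic group with a finite symmetric generating set $S$, word metric $d$ and word length $|\cdot|$. We write $\|p\|$ for the length of a path or a word. A path is a $(\lambda,c)$-quasi-geodesic if the endpoints of each subpath $q$ are at distance at least $\lambda\|q\|-c$. We use without comment the Morse lemma, the thinness of polygons and the local-to-global principle for quasi-geodesics \cite{CDP}.

\subsection{Quasi-convex actions}

A $G$-set $X$ is \textbf{quasi-convex} if it has finitely many orbits and its point stabilizers are quasi-convex. For $x\in X$ and a finite set $Z\subseteq X$, put
\[
Y_x(Z)=\{g\in G: g\inv x\in Z\}.
\]
This is a finite union of right cosets of $G_x$, and $gY_x(Z)=Y_{gx}(Z)$. Its $D$-neighborhood is $Y_x(B_DZ)$, where $B_D$ is the ball of radius $D$ in $G$.

\begin{lemma}\label{lem:qc}
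Let $X$ be a quasi-convex $G$-set.
\begin{enumerate}[label=(\roman*)]
\item For each finite $Z\subseteq X$ there is a finite $Z'\subseteq X$ such that, for all $x$, every geodesic with endpoints in $Y_x(Z)$ has all its vertices in $Y_x(Z')$.
\item The set $\Per(g)$ is finite for every $g\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $Y_x(Z)$ is quasi-convex, and there are finitely many of these sets up to translation. This gives (i).

For (ii), let $Z$ meet every orbit. Suppose that $g^jx=x$ with $j\geq1$, and take $y\in Y_x(Z)$. For large $k$, a geodesic from $g^{-jk}y$ to $g^{jk}y$ passes within a distance $D$ of $1$, where $D$ depends only on $g$. Both endpoints are in $Y_x(Z)$, so $x\in B_DZ'$.
\end{proof}

\subsection{Small cancellation}

Let $\Rc$ be a finite set of words in $S$, closed under inversion and cyclic shifts. It satisfies Olshanskii's condition $C_1(\eps,\mu,\lambda,c,\rho)$ if every $R\in\Rc$ is a $(\lambda,c)$-quasi-geodesic of length at least $\rho$, and if $\max(\|U\|,\|U'\|)<\mu\|R\|$ in each of the following situations. Here $J$ and $J'$ are words of length at most $\eps$.
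\begin{itemize}
\item The words $U$ and $U'$ are prefixes of $R$ and of some $R'\in\Rc$, and in $G$ we have $U'=JUJ'$ and $R'\neq JRJ\inv$.
\item The word $R$ is spelled $UVU'V'$, and $U'=JU^{\pm1}J'$ in $G$.
\end{itemize}
The following statement combines \cite[Lemmas~6.6, 6.7 and~7.2]{Ols}; see also \cite[Lemmas~4.4, 5.1 and~6.3]{Osi}.

\begin{theorem}[Olshanskii]\label{thm:ols}
Let $G$ be non-cyclic, $0<\lambda\leq1$ and $c\geq0$. For every sufficiently small $\mu>0$ there are $\eps$ and $\rho$ with the following property. If $\Rc$ satisfies $C_1(\eps,\mu,\lambda,c,\rho)$ and has normal closure $N$, then:
\begin{enumerate}[label=(\roman*)]
\item $G/N$ is hyperbolic and torsion-free;
\item every geodesic word representing a nontrivial element of $N$ has a subword $V$ such that $JVJ'=U$ in $G$, where $\|J\|,\|J'\|\leq\eps$, and $U$ is a prefix of some $R\in\Rc$ with $\|U\|>(1-23\mu)\|R\|$.
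\end{enumerate}
\end{theorem}

\subsection{A family of relators}\label{sec:words}

Let $a\neq1$ and $E=C(a)$. Let $b,h\in G\smallsetminus E$, and assume that $a,b,h\in S$. For $m\geq2$, consider the word
\[
R_m=h\,a^{e_1}\,b\,a^{e_2}\,b\cdots b\,a^{e_m},\qquad e_i=m(m+i).
\]
Words of this kind are standard since \cite{Ols}. The length $L$ of $R_m$ is at least $m^3$. Let $\Rc_m$ be the set of cyclic shifts of $R_m^{\pm1}$.

A \textbf{line} is a bi-infinite path in the Cayley graph whose label repeats $R_m$, or repeats $R_m\inv$. Its \textbf{period} is the element of $G$ which shifts it $L$ steps forward. The period equals $vRv\inv$, where $v$ is any vertex of the line and $R\in\Rc_m$ is the word read from $v$.

A line alternates between \textbf{blocks}, labeled $a^{\pm e_i}$, and \textbf{links}, which are edges labeled $b^{\pm1}$ or $h^{\pm1}$. Blocks have length between $m^2$ and $2m^2$. Each block lies in a left coset of $E$, and consecutive blocks lie in distinct cosets. The $2m$ exponents $\pm e_i$ differ pairwise by at least $m$.

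\begin{lemma}\label{lem:words}
There are $\lambda$ and $c$ such that all lines are $(\lambda,c)$-quasi-geodesics when $m$ is large. For all $\eps$, $\mu>0$ and $\rho$, the set $\Rc_m$ satisfies $C_1(\eps,\mu,\lambda,c,\rho)$ when $m$ is large.
\end{lemma}

\begin{proof}
Since $E$ is malnormal and quasi-convex, its cosets have \emph{bounded overlap}: for each $D$, the $D$-neighborhoods of two distinct left cosets meet in a set of diameter bounded in terms of $D$. Hence the words $a^isa^j$, with $s\in\{b,h\}^{\pm1}$ and $i,j\in\mathbb Z$, are uniformly quasi-geodesic. Any subpath of a line of length at most $m^2$ is labeled by a subword of such a word. The local-to-global principle gives the first assertion.

Fix $\eps$ and $\mu$. Below, ``bounded'' means bounded independently of $m$. Let $p$ and $p'$ be subpaths of lines whose initial points are $\eps$-close and whose terminal points are $\eps$-close. Assume $\|p\|\geq\mu L$. The two paths fellow travel at bounded distance. For large $m$, the path $p$ contains four consecutive blocks $q_0,q_1,q_2,q_3$, separated by links $s_0,s_1,s_2$.

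Each $s_j$ is at bounded distance from a link $s_j'$ of $p'$. Otherwise a single block of $p'$ would follow $p$ for a long time on both sides of $s_j$. By bounded overlap, $q_j$ and $q_{j+1}$ would then lie in the same coset.

For $j=1,2$, the part of $p'$ between $s_{j-1}'$ and $s_j'$ stays at bounded distance from $q_j$. So all its blocks lie in the coset of $q_j$, and it is therefore a single block $q_j'$. The blocks $q_j$ and $q'_j$ lie in one coset of the cyclic group $E$, and their endpoints are at bounded distance. Their exponents thus differ by a bounded amount, so they are equal for large $m$.

Consequently $s_1$ and $s_1'$ occupy the same position in the same periodic label. Let $s$ be their common label, and let $v,v'$ be their origins. Both $v\inv v'$ and $s\inv v\inv v's$ lie in $E$, so $v=v'$ by malnormality. Hence the two lines coincide.

Suppose now that $\max(\|U\|,\|U'\|)\geq\mu L$ in the definition of $C_1$. In the first situation, the lines reading $R$ from $J$ and $R'$ from $1$ coincide. Comparing periods gives $R'=JRJ\inv$, which is excluded. In the second, the disjoint subwords $U$ and $U'$ both contain a whole block of the same length, flanked by links. This is impossible because the $e_i$ are distinct.
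\end{proof}

\section{Models and their free extensions}

Fix a class $\Fc$ as in Section~\ref{sec:free}.

\begin{definition}
A \textbf{model} $(G,X)$ is an action of a torsion-free hyperbolic group $G$ by automorphisms of a possibly empty structure $X$, such that $X$ is a quasi-convex $G$-set, there are finitely many orbits of hyperedges, and all finite substructures of $X$ are in $\Fc$.

A \textbf{morphism} $(G,X)\to(G',X')$ is a group homomorphism together with an equivariant map sending hyperedges to hyperedges. Let $Z\subseteq X$ and $\Sigma\subseteq G\smallsetminus\{1\}$ be finite. The morphism \textbf{respects} $(Z,\Sigma)$ if it restricts to an embedding of $Z$ and if, for each $g\in\Sigma$ with image $g'$, we have $g'\neq1$ and the maps $\Per(g)\to\Per(g')$ and $C(g)\to C(g')$ are onto.
\end{definition}

\begin{lemma}[Adding a point]\label{lem:point}
Let $(G,X)$ be a model, let $A\subseteq X$ be finite, and let $A\cup\{p\}\in\Fc$ be a one-point extension of $A$. There is a model $(G,X')$ containing $X$ in which this extension is realized, and the inclusion respects every pair $(Z,\Sigma)$.
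\end{lemma}

\begin{proof}
Add a free orbit $Gp$, together with the translates of the hyperedges of $A\cup\{p\}$ that contain $p$. Every clique lies in $X$ or in a translate of $A\cup\{p\}$, so (F1) applies. Nontrivial elements have no periodic point in $Gp$.
\end{proof}

\begin{proposition}[Adding a letter]\label{prop:letter}
Let $(G,X)$ be a model and let $\varphi:A\to B$ be an isomorphism between finite substructures. There is a model $(G*\la t\ra,X')$ containing $X$ in which $t$ extends $\varphi$, and the inclusion respects every pair $(Z,\Sigma)$. If the point stabilizers of $X$ are free, so are those of $X'$.
\end{proposition}

\begin{proof}
Let $G'=G*\la t\ra$. Its Bass--Serre tree $\Tree$ has vertex set $G'/G$, with an edge joining $wG$ to $wtG$ for each $w\in G'$. Edge stabilizers are trivial. The induced $G'$-set $G'\times_GX$ has one copy $wX$ of $X$ over each vertex $wG$. Let $X'$ be obtained by identifying $wtx$ with $w\varphi(x)$, for all $w\in G'$ and $x\in A$. Its hyperedges are those of the copies.

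Over any finite subtree, this gluing is an iterated free amalgam of copies of $X$. Hence each copy is a substructure of $X'$, and all finite substructures of $X'$ are in $\Fc$. We have $X\cap tX=B$ and $X\cap t\inv X=A$. The vertices whose copy contains a given point $x$ span a subtree $\Tree_x$. There are finitely many orbits of points and of hyperedges.

Let $g\in G\smallsetminus\{1\}$. Its centralizer in $G'$ is contained in $G$. If $g$ fixed a point $x\notin X$, it would fix the path from the vertex $G$ to $\Tree_x$, which contains an edge. Applying this to the powers of $g$, we see that $g$ has no new periodic points. So the inclusion respects every pair.

The group $G'_x$ acts on $\Tree_x$ with trivial edge stabilizers, and its vertex stabilizers are conjugate to point stabilizers of $X$. So it is free if these are free.

It remains to show that $G'_z$ is quasi-convex for $z\in X$. Let $Z'$ be given by Lemma~\ref{lem:qc} for the set $A\cup B\cup\{z\}$. A geodesic word in $S\cup\{t^{\pm1}\}$ representing $y\in G'_z$ has the form $g_0t^{\pm1}g_1\cdots t^{\pm1}g_k$, where the $g_i$ are geodesic words in $S$. It traces the geodesic of $\Tree$ from $G$ to $yG$, which lies in $\Tree_z$. Hence $u\inv z\in A\cup B$ whenever $u$ is a prefix ending just before or just after a letter $t^{\pm1}$. Applying Lemma~\ref{lem:qc} to each $g_i$, we get $u\inv z\in Z'$ for every prefix $u$. So the geodesic stays in finitely many right cosets of $G'_z$, independent of $y$.
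\end{proof}

\section{Fillings}

The next proposition forces an element into a subgroup whenever the periodic points allow it.

\begin{proposition}\label{prop:fill}
Let $(G,X)$ be a model, and let $Z_0\subseteq X$ and $\Sigma\subseteq G\smallsetminus\{1\}$ be finite. Let $a,b\in G$ be non-commuting, and let $h\in G$ fix $F=\Per(a)\cap\Per(b)$ pointwise. There is a normal subgroup $N$ such that $\bar G=G/N$ and $\bar X=N\backslash X$, with the images of the hyperedges of $X$, form a model with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\bar h\in\la\bar a,\bar b\ra$.
\item The projection respects $(Z_0,\Sigma)$.
\item Two points of $\bar X$ with a nontrivial common stabilizer have lifts whose common stabilizer maps onto it.
\item Each map $G_x\to\bar G_{\bar x}$ is onto. It is injective if $F=\emptyset$.
\end{enumerate}
\end{proposition}

\subsection{Choice of the relator}

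Consider the quasi-convex $G$-set
\[
\hat X=X\sqcup\bigsqcup_{g\in\Sigma}G/C(g),
\]
and let $o_g$ be the base point of $G/C(g)$. By malnormality, $o_g$ is the only periodic point of $g$ in this orbit. Since $a$ and $b$ do not commute, they have no common periodic point in it. So $F$ is unchanged if we compute it in $\hat X$.

Replacing $a$ and $b$ by powers, we may assume that each of them fixes all its periodic points in $\hat X$. Replacing $h$ by $hb$ if necessary, we may assume that $h\notin C(a)$. Now $a$, $b$ and $h$ all fix $F$ pointwise. Choose $S$ containing them, and take $\lambda$ and $c$ from Lemma~\ref{lem:words}. Fix $\mu>0$, small enough for Theorem~\ref{thm:ols}, such that
\begin{equation}\label{eq:mu}
(1+\lambda)(1-27\mu)>1.
\end{equation}
Let $\eps$ be given by that theorem, and let $N$ be the normal closure of $R_m$, for a large $m$ to be chosen. Then $\bar G$ is hyperbolic and torsion-free, and (i) holds.

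Fix a finite set $Z\subseteq\hat X$ which meets every orbit and contains:
\begin{itemize}
\item the set $Z_0$;
\item the entries of one hyperedge from each orbit of hyperedges;
\item for each $g\in\Sigma$, some point moved by $g$ and its image under $g$.
\end{itemize}
Write $Y_x=Y_x(Z)$. Note that $Y_x\cap Y_{x'}\neq\emptyset$ whenever $x\sim x'$.

\subsection{The shortening lemma}

\begin{lemma}\label{lem:transverse}
Let $Z_1\subseteq\hat X$ be finite. The following holds for all large $m$. If a subpath $p$ of a line satisfies $\mu L\leq\|p\|\leq L$ and has both endpoints in $Y_x(Z_1)$, then $Gx$ meets $F$ and the period of the line fixes $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:qc} and the Morse lemma, there is a finite set $Z_2$, independent of $m$ and $x$, such that $v\inv x\in Z_2$ for all vertices $v$ of $p$. For large $m$, blocks are longer than $|Z_2|$, and $p$ contains $|Z_2|+1$ consecutive blocks whose links are all labeled $b$, or all labeled $b\inv$.

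As $v$ runs along one of these blocks, $v\inv x$ is repeatedly moved by $a^{\pm1}$ inside $Z_2$. So it is periodic for $a$, hence constant along the block. From one block to the next it is moved by $b^{\pm1}$ inside $Z_2$, so it is periodic for $b$ as well. Thus $v\inv x\in F$. This point is fixed by every letter of $R_m$, so the period $vRv\inv$ fixes $x$.
\end{proof}

A geodesic in the Cayley graph of $G$ is \textbf{carried by} $x\in\hat X$ if its endpoints lie in $Y_x$. It is \textbf{taut} if it projects to a geodesic of $\bar G$. An element $y$ is taut if it has minimal length in $yN$. Equivalently, the geodesics $[1,y]$ are taut.

\begin{lemma}\label{lem:short}
The following holds for all large $m$. For every $g\in G$ and $n\in N\smallsetminus\{1\}$, there is $r\in N$ with
\[
d(rg,ng)<d(g,ng)
\]
and with the following property. Consider any path from $g$ to $ng$ made of at most four geodesic sides, each of which is either carried by a specified point or taut. Assume that any two sides of the second kind are more than $2L$ apart. Then one of the specified points is fixed by $r$, and its orbit meets $F$.
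\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ols}, there is a subpath $p$ of a line with $(1-23\mu)L<\|p\|\leq L$, whose endpoints $p_-,p_+$ are $\eps$-close to points $u,u'$ appearing in this order on a geodesic $[g,ng]$. Let $r$ be the period of the line. Then $d(rp_-,p_+)\leq23\mu L$, so
\[
d(rg,ng)\leq d(g,u)+23\mu L+2\eps+d(u',ng).
\]
On the other hand, $d(u,u')\geq\lambda(1-23\mu)L-c-2\eps$. By \eqref{eq:mu}, this exceeds $23\mu L+2\eps$ for large $m$, which proves the inequality.

Now consider a path as in the statement. Every vertex of $p$ is within a distance $D$ of one of its sides, where $D$ is independent of $m$. For each side that comes within $D$ of $p$, let $p_i$ be the smallest subpath containing all vertices of $p$ within $D$ of that side. Then $\sum_i\|p_i\|\geq\|p\|-3$.

If $L\geq2D$, at most one taut side contributes to this sum. For such a side, the endpoints of $p_i$ are at distance at least $\lambda\|p_i\|-c-4D$ in $\bar G$. The rest of the relator joins them in $\bar G$ by a path of length $L-\|p_i\|$. Therefore
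\[
\|p_i\|\leq\frac{L+c+4D}{1+\lambda}.
\]
By \eqref{eq:mu}, the carried sides contribute at least $4\mu L$ when $m$ is large. So $\|p_i\|\geq\mu L$ for a side carried by some $x$. The endpoints of $p_i$ lie in $Y_x(B_DZ')$, with $Z'$ as in Lemma~\ref{lem:qc}. Lemma~\ref{lem:transverse} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fill}}

Fix $m$ large enough for Theorem~\ref{thm:ols} and Lemma~\ref{lem:short}.

\paragraph{Step 1. Taut representatives.}

\begin{claim}\label{cl:taut}
If $y$ is taut, $z,z'\in Z$ and $yz\in Nz'$, then $yz=z'$.
\end{claim}

\begin{cproof}
Choose $n\in N$ of minimal length with $yz=nz'$, and suppose $n\neq1$. The side $[1,y]$ is taut, and $[y,n]$ is carried by $yz$. Lemma~\ref{lem:short} gives $r\in N$ fixing $yz$ with $|r\inv n|<|n|$. Since $yz=r\inv nz'$, this contradicts minimality.
\end{cproof}

Taking $y=1$ shows that the projection is injective on $Z$. Suppose that the image of a tuple $\mathbf z$ from $Z_0$ satisfies some relation. This image is also that of $y\mathbf z'$, where $y$ is taut and $\mathbf z'$ is a tuple from $Z$ satisfying the relation. By the claim, $\mathbf z=y\mathbf z'$. So the projection embeds $Z_0$.

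Let $z\in Z$. A geodesic of $\bar G$ from $1$ to an element of $\bar G_{\bar z}$ lifts to a geodesic $[1,y]$ with $y$ taut. By the claim, $y\in G_z$. The lift stays uniformly close to $G_z$, so $\bar G_{\bar z}$ is quasi-convex.

\paragraph{Step 2. Stabilizers.}
The maps $G_x\to\bar G_{\bar x}$ are onto by the definition of $\bar X$. If $1\neq n\in N\cap G_x$ and $g\in Y_x$, then $[g,ng]$ is carried by $x$, so $F\neq\emptyset$ by Lemma~\ref{lem:short}. This proves (iv).

We prove (iii) for all of $\hat X$. After translating, the two points have lifts $z'$ and $x=yz$, with $z,z'\in Z$ and $y$ taut. Their common stabilizer in $\bar G$ is infinite, so it is generated by its elements $\bar k$ of length greater than $2|y|+2L$. It suffices to lift such a $\bar k$ to $G_{z'}\cap G_x$.

Choose lifts $k_1\in G_{z'}$ and $k_2\in G_x$ of $\bar k$ minimizing $d(k_1y,k_2y)$. Suppose that $n=k_2k_1\inv\neq1$. Join $k_1y$ to $nk_1y=k_2y$ by the sides
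\[
[k_1y,k_1],\qquad[k_1,1],\qquad[1,y],\qquad[y,k_2y].
\]
The first and third are taut and more than $2L$ apart. The second is carried by $z'$, and the fourth by $x$. Let $r$ be given by Lemma~\ref{lem:short}. If $r$ fixes $z'$, replace $k_1$ by $rk_1$. If $r$ fixes $x$, replace $k_2$ by $r\inv k_2$. Either way the distance decreases, a contradiction. So $k_1=k_2$, which proves (iii).

Let $g\in\Sigma$. By the choice of $Z$ and Step 1, $\bar g\neq1$. If $\bar x\in N\backslash\hat X$ is periodic for $\bar g$, then $\bar x$ and $\bar o_g$ have a nontrivial common stabilizer. By (iii), $\bar x$ has a lift fixed by a nontrivial element of $C(g)$, and this lift is periodic for $g$.

In particular, $\bar o_g$ is the only periodic point of $\bar g$ in its orbit. So $C(\bar g)$ fixes $\bar o_g$, and it is therefore the image of $C(g)$. Together with Step 1, this proves (ii).

\paragraph{Step 3. Cliques.}
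It remains to show that the cliques of $\bar X$ are in $\Fc$. The projection is injective on each clique of $X$, because any two $\sim$-related points have a common translate in $Z$.

\begin{claim}\label{cl:clique}
Let $P,Q\subseteq X$ be finite and nonempty, and let $x\in X$ and $x'\in Nx$. Assume that $x\sim u\sim v\sim x'$ for all $u\in P$ and $v\in Q$. Then $N_{(P)}x$ meets $N_{(Q)}x'$.
\end{claim}

\begin{cproof}
Consider all quadruples $(x_1,x_2,n,g)$ with
\[
x_1\in N_{(P)}x,\qquad x_2\in N_{(Q)}x',\qquad n\in N,\qquad nx_1=x_2,\qquad g\in Y_{x_1}.
\]
Choose one minimizing $d(g,ng)$. Suppose $n\neq1$, and let $r$ be given by Lemma~\ref{lem:short}. For any $u\in P$ and $v\in Q$, we can join $g$ to $ng\in Y_{x_2}$ by four sides carried by $x_1$, $u$, $v$ and $x_2$. So $r$ fixes one of these four points.

Since $r$ does not depend on $u$ and $v$, it fixes $x_1$, or $x_2$, or all of $P$, or all of $Q$. If it fixes $x_1$ or all of $P$, consider $(rx_1,x_2,nr\inv,rg)$. Otherwise consider $(x_1,r\inv x_2,r\inv n,g)$. In both cases we get an admissible quadruple with the smaller distance $d(rg,ng)$. Hence $n=1$.
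\end{cproof}

\emph{Every clique of $\bar X$ lifts to a clique of $X$.} Suppose that $\{x_1,\dots,x_k\}$ is a clique and that $\bar x\sim\bar x_i$ for all $i$. For each $i$, some lift of $\bar x$ is $\sim$-related to $x_i$. Apply the claim successively with $P=\{x_1,\dots,x_j\}$ and $Q=\{x_{j+1}\}$. This produces one lift related to all the $x_i$, and we conclude by induction on $k$.

\emph{Two cliques of $X$ with the same image are $N$-translates.} This is clear for singletons. By induction on the size, we may assume that the cliques are $P\cup\{x\}$ and $P\cup\{x'\}$, with $x'\in Nx$. The claim with $Q=P$ gives $x'\in N_{(P)}x$.

Now let $A$ be a clique of $X$, and let $\mathbf a$ be a tuple from $A$ whose image satisfies some relation. This image has a lift $\mathbf a'$ satisfying the relation. The entries of $\mathbf a$ and of $\mathbf a'$ form two cliques with the same image, so $\mathbf a\in N\mathbf a'$. Hence $\mathbf a$ satisfies the relation too, and the projection embeds $A$.

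Every clique of $\bar X$ is thus isomorphic to a substructure of $X$. By (F1), $(\bar G,\bar X)$ is a model. \qed

\begin{corollary}\label{cor:kill}
Let $(G,X)$ be a model and let $K\leq G$ be non-cyclic, with $\Per(K)=\emptyset$. For any $(Z,\Sigma)$ there is a surjective morphism onto a model $(\bar G,\bar X)$ which respects $(Z,\Sigma)$, maps $K$ onto $\bar G$, and induces isomorphisms of point stabilizers.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:pair}, $K$ contains non-commuting elements $a,b$ with no common periodic point. These two properties persist if we add $a,b,[a,b]$ to $\Sigma$ and $\Per(a)\cup\Per(b)$ to $Z$. Apply Proposition~\ref{prop:fill} to each generator $h$ of $G$ in turn.
\end{proof}

\section{Rigidity results}

\subsection{Construction of tight subgroups}\label{sec:limit}

By Proposition~\ref{prop:tight}, the next statement implies Theorem~\ref{thm:main} and Corollary~\ref{cor:sym}.

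\begin{theorem}
Let $M$ be free homogeneous, and let $G_0$ be a non-cyclic torsion-free hyperbolic group. Then some $2$-generated quotient of $G_0$ is a tight subgroup of $\Aut(M)$.
\end{theorem}

\begin{proof}
We build models $(G_n,X_n)$ and finite sets $Z_n\subseteq X_n$ and $\Sigma_n\subseteq G_n\smallsetminus\{1\}$. The morphism from stage $n$ to stage $n+1$ will respect $(Z_n,\Sigma_n)$ and map these sets into $Z_{n+1}$ and $\Sigma_{n+1}$. We use the same letter for an object and its images at later stages. Pick non-commuting $a_0,b_0\in G_0$, and start with $X_0=Z_0=\emptyset$ and $\Sigma_0=\{a_0,[a_0,b_0]\}$.

Stage $n$ gives rise to the countably many tasks below. By a diagonal enumeration, each task is carried out at some later step. If its condition fails at that time, nothing is done.
\begin{enumerate}[label=(\alph*)]
\item For $x\in X_n$, add $x$ to the current set $Z$. For $g\in G_n$, add $g$ to the current set $\Sigma$ if it is still nontrivial.
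\item For a one-point extension in $\Fc$ of a subset of $Z_n$, apply Lemma~\ref{lem:point} and add the new point to $Z$.
\item For an isomorphism between substructures of $Z_n$, apply Proposition~\ref{prop:letter}.
\item For $a,b,h\in G_n$, apply Proposition~\ref{prop:fill} if $a$ and $b$ do not commute and $h$ fixes $\Per(a)\cap\Per(b)$ pointwise.
\end{enumerate}
Let $(\Gamma,X)$ be the direct limit, where the hyperedges of $X$ are the images of those of the $X_n$. The group $\Gamma$ is torsion-free. Each $Z_n$ embeds in $X$, and by (a) each finite subset of $X$ lies in the image of some $Z_n$. So $X\cong M$ by (b), and the image of $\Gamma$ in $\Aut(M)$ is dense by (c).

Every $\gamma\neq1$ is the image of an element $g$ of some $\Sigma_n$. Commuting with $\gamma$ and being periodic for $\gamma$ are both witnessed at a finite stage. Hence $C(\gamma)$ and $\Per(\gamma)$ are the images of $C(g)$ and $\Per(g)$. So $\Gamma$ is of cyclic type and satisfies (T1). In particular it acts faithfully.

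For (T2), let $\alpha,\beta$ be non-commuting, and let $\eta$ fix $\Per(\alpha)\cap\Per(\beta)$ pointwise. Choose $n$ and preimages $a,b,h\in G_n$ with $a\in\Sigma_n$ and $\Per(a)\cup h\Per(a)\subseteq Z_n$. At any later stage, let $x\in\Per(a)\cap\Per(b)$. Then $x$ and $hx$ are in the current set $Z$ and have the same image in $X$, so $hx=x$. The condition of task (d) therefore holds when its turn comes, and $\eta\in\la\alpha,\beta\ra$.

Finally, the images of $a_0$ and $b_0$ do not commute, and $a_0$ never acquires a periodic point. By (T2), these two images generate $\Gamma$.
\end{proof}

\subsection{Prescribing the space of subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
We repeat the construction with additional orbits, whose stabilizers form the required space.

\paragraph{Step 1. Encoding $\Omega$ by a forest.}
Fix a metric on $\Omega$. We define a countable forest $\mathsf T$ of nonempty compact open sets, ordered by reverse inclusion. Its roots form a partition of $\Omega$. Given a node of depth $k$, remove one of its points and partition the rest into countably many (possibly no) compact open sets of diameter at most $2^{-k}$. These are its children.

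A \textbf{path} is a nonempty downward closed chain of $\mathsf T$, finite or infinite. Paths form a subspace of $\{0,1\}^{\mathsf T}$. Sending a point to the set of nodes containing it is a continuous bijection from $\Omega$ onto the space of paths. By compactness, each root $\sigma$ is homeomorphic to the space $[\sigma]$ of paths containing $\sigma$.

\paragraph{Step 2. Ordered models.}
Let $\Fc$ be the class of finite sets. We consider models $(G,X\sqcup W)$ in which $W$ is a disjoint union of orbits $Gw_\tau$, indexed by a finite downward closed subset of $\mathsf T$. The stabilizer $H_\tau$ of $w_\tau$ is required to be non-decreasing in $\tau$. Points of $Gw_\tau$ have \textbf{type} $\tau$.

Order $W$ by $gw_\sigma\leq gw_\tau$ for $\sigma\leq\tau$, and let points of $X$ be comparable only to themselves. A point of type $\sigma$ has exactly one point above it of each available type $\tau\geq\sigma$. We also require:
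\begin{enumerate}
\item[($*$)] if a nontrivial finitely generated subgroup fixes $v\in W$ and $v'\in X\sqcup W$, then it fixes a point lying below both.
\end{enumerate}
By ($*$), a nontrivial element fixes at most one point of each type. Suppose that $g\neq1$ has a periodic point $v\in W$. A power of $g$ fixes $v$ and $gv$, so $g$ fixes $v$. Moreover $g$ has no periodic point in $X$. Since descending chains in $W$ are finite, ($*$) also shows that a nontrivial finitely generated subgroup fixing a point of $W$ has a \emph{least} fixed point. Its fixed points are then exactly the points above that one.

These requirements survive adding a free orbit to $X$. They survive Proposition~\ref{prop:fill} by items (iii) and (iv). They also survive Proposition~\ref{prop:letter} if $A,B\subseteq X$, or if $A=B=\{w_\tau\}$ with $\tau$ maximal. Indeed, in both cases let $K\neq1$ fix distinct points $v,v'$, with $v$ in the new set $W$. The $K$-invariant subtrees $\Tree_v$ and $\Tree_{v'}$ share no edge. They are not disjoint, since edge stabilizers are trivial. So they meet in one vertex, which $K$ fixes. After a translation, $K$, $v$ and $v'$ belong to the old model, where ($*$) holds.

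We need one more operation, which \textbf{adds a node} $\tau$ whose parent $\sigma$ is already present. First add an orbit $Gw_\tau$ with $H_\tau=H_\sigma$; if $\tau$ is a root, add a free orbit instead. This preserves ($*$), since each new point has trivial stabilizer or the same stabilizer as an old point below it. Then apply Proposition~\ref{prop:letter} twice with $A=B=\{w_\tau\}$, obtaining letters $t_\tau$ and $t'_\tau$. The only periodic point of $t_\tau$ is $w_\tau$, as one sees on its axis in the Bass--Serre tree. Put $t_\tau$ and $[t_\tau,t'_\tau]$ in $\Sigma$.

This operation may give an element of $\Sigma$ new periodic points, but each of them lies above an old one. In the rest of this proof, we weaken the definition of ``respects'' to allow this.

\paragraph{Step 3. The limit.}
Run the construction of Section~\ref{sec:limit}. Tasks (b) and (c) are applied inside $X$ only, and periodic points in (d) are taken in $X\sqcup W$. We also add all nodes of $\mathsf T$, one at a time. Let $(\Gamma,X\sqcup W)$ be the limit, and now write $H_\tau=\Gamma_{w_\tau}$.

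As before, $\Gamma$ is of cyclic type and highly transitive on $X$, and nontrivial elements have finitely many periodic points in $X$. Condition ($*$) passes to the limit. The element $a_0$ has no periodic point, and the fixed points of $t_\tau$ are the $w_\upsilon$ with $\upsilon\geq\tau$. For non-commuting $\alpha,\beta\in\Gamma$, we have the following alternative.
\begin{enumerate}[label=(\Roman*)]
\item If $\alpha,\beta$ have no common fixed point in $W$, then $\la\alpha,\beta\ra\supseteq\Gamma_{(F)}$, where $F=\Per(\alpha)\cap\Per(\beta)$ is a finite subset of $X$.
\item Otherwise $\la\alpha,\beta\ra=\Gamma_w$, where $w$ is their least common fixed point.
\end{enumerate}
The proof of (I) is that of (T2). For (II), let $\eta\in\Gamma_w$, and choose a stage at which preimages $a,b,h$ of $\alpha,\beta,\eta$ fix a preimage of $w$. At every later stage this point is the least common fixed point of $a$ and $b$, since a strictly lower one would remain strictly lower in the limit. So $h$ fixes $\Per(a)\cap\Per(b)$, and task (d) gives $\eta\in\la\alpha,\beta\ra$.

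By (I), the images of $a_0$ and $b_0$ generate $\Gamma$.

\paragraph{Step 4. The subgroups.}
Let $\Lambda\leq\Gamma$ be non-cyclic. Suppose first that some nontrivial element of $\Lambda$ fixes no point of $W$. By (I) and Lemma~\ref{lem:pair}, applied to $X$, the group $\Lambda$ satisfies \eqref{eq:sandwich} for a finite $F\subseteq X$. Call such subgroups \emph{open}. As in Proposition~\ref{prop:tight}, each nontrivial element lies in finitely many cyclic or open subgroups.

Suppose now that every element of $\Lambda$ fixes a point of $W$. Each $\Gamma_{(F)}$ contains nontrivial elements fixing a point of $X$, and these fix no point of $W$. So case (I) never occurs in $\Lambda$. By (II), after conjugation, $\Lambda$ contains $H_\sigma$ for some root $\sigma$. Let
\[
\pi=\{\tau\geq\sigma:H_\tau\leq\Lambda\}.
\]
A nontrivial $\gamma\in\Lambda$ fails to commute with one of $t_\sigma,t'_\sigma$. The fixed points of either letter are the $w_\tau$ with $\tau\geq\sigma$. By (II), $\gamma\in H_\tau$ for some $\tau\in\pi$. If $\tau,\tau'\in\pi$ were incomparable, then $t_\tau$ and $t_{\tau'}$ would have no common fixed point, and would be a pair as in (I). So $\pi$ is a path, and $\Lambda$ equals
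\[
\Lambda_\pi=\bigcup_{\tau\in\pi}H_\tau.
\]

Each $\Lambda_\pi$ omits $a_0$. It is malnormal, because a nontrivial element fixes at most one point of each type. So it is neither normal nor the stabilizer of a $2$-transitive action. The arguments of Proposition~\ref{prop:tight} handle the cyclic and open subgroups. We conclude that $\Gamma$ is simple and that $X$ is its only $2$-transitive action.

\paragraph{Step 5. The topology.}
For a root $\sigma$, let $C_\sigma=\{\Lambda_\pi:\pi\in[\sigma]\}$. Since $t_\sigma$ has no periodic point in $X$, the only open subgroup containing it is $\Gamma$. By Step 4, $C_\sigma$ is therefore the set of proper subgroups containing $t_\sigma$ and $t'_\sigma$. It is compact and open, as $\Gamma$ is finitely generated. The map $\Lambda\mapsto\{\tau:t_\tau\in\Lambda\}$ is a continuous bijection $C_\sigma\to[\sigma]$, hence a homeomorphism.

The nontrivial cyclic subgroups and the open subgroups are isolated. Indeed, an element $\gamma\neq1$ with no fixed point in $W$ lies in finitely many subgroups. This covers all open subgroups and some cyclic ones. If instead $\gamma$ has a least fixed point $w\in W$, then all but finitely many subgroups containing $\gamma$ contain the non-cyclic group $\Gamma_w$. So $\la\gamma\ra$ has a finite neighborhood.

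Thus $V=\Sub(\Gamma)\smallsetminus\{\{1\}\}$ is covered by isolated points and by the conjugates $g\cdot C_\sigma$. Suppose that $g\cdot C_\sigma$ meets $g'\cdot C_{\sigma'}$. Then $gt_\sigma g\inv$ and $g't_{\sigma'}g'^{-1}$ have a common fixed point in $W$, so $g\inv g'$ fixes some $w_\tau$.

Given $g_1,\dots,g_k\in\Gamma$, choose distinct $x_i\in X$ such that the $g_ix_i$ are distinct. By high transitivity, there is $g\notin\{g_1,\dots,g_k\}$ with $gx_i=g_ix_i$ for all $i$. Each $g\inv g_i$ is nontrivial and fixes a point of $X$, so it fixes no point of $W$. It follows that every $C_\sigma$ has a conjugate avoiding any given compact subset of $V$.

So every compact open subset of $\N\times\Omega$ has a compact open copy in $V$ avoiding any given compact set. The same holds with the two spaces exchanged, because $\Omega$ has an isolated point. Both spaces are countable unions of compact open sets, so a back-and-forth argument gives $V\cong\N\times\Omega$. The compact space $\Sub(\Gamma)$ is the one-point compactification of $V$.
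\end{proof}

\begin{corollary}\label{cor:ordinals}
A countable space is homeomorphic to $\Sub(\Gamma)$ for some infinite finitely generated simple group $\Gamma$ if and only if it is homeomorphic to $\omega^\alpha+1$ with $1\leq\alpha<\omega_1$. Every nonzero countable ordinal is the Cantor--Bendixson rank of $\Sub(\Gamma)$ for some such group. In both statements $\Gamma$ can be taken highly transitive.
\end{corollary}

\begin{proof}
Suppose that $\Sub(\Gamma)$ is countable. Its last nonempty derivative is finite and invariant, so it consists of normal subgroups. The space is infinite and $\Gamma$ is isolated, so this derivative is the single point $\{1\}$. By the Mazurkiewicz--Sierpi\'nski classification of countable compact spaces, $\Sub(\Gamma)\cong\omega^\alpha+1$ for some $\alpha\geq1$.

Conversely, Theorem~\ref{thm:space} with $\Omega=[0,\omega^\alpha)$ gives a countable space whose $\alpha$-th derivative is a point. With $\Omega=[0,\omega^\alpha)\sqcup\{0,1\}^\N$, it gives a space whose derivatives stabilize exactly at step $\alpha$.
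\end{proof}

\section{Genericity results}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $G_0$ be the given group, fix $a_0\in G_0\smallsetminus\{1\}$, and let $\Fc$ be the class of finite sets. We build a sequence of models as in Section~\ref{sec:limit}, starting from $(G_0,\emptyset)$. This time we only require that the maps be injective on the sets $Z_n$, that $a_0$ remain nontrivial, and that all point stabilizers be free.

At every stage, the image of $G_0$ is then an infinite Kazhdan group, so it is not virtually free. Hence it is non-cyclic and has no finite orbit.

We keep the tasks that add points to $Z$ and the tasks (c). We add two further kinds.
\begin{enumerate}[label=(\alph*),start=5]
\item For finite subsets $I,O\subseteq G_n$, let $K$ be the subgroup generated by $I$ in the current group $G$. If $K$ is non-cyclic and has no finite orbit, apply Corollary~\ref{cor:kill} to it. Otherwise add two copies of $G/K$ to the current $G$-set, and put the cosets $K$ and $oK$, for $o\in O$, of both copies in $Z$.
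\item For $g\in G_n$, if $g$ is still nontrivial, apply Corollary~\ref{cor:kill} to its normal closure.
\end{enumerate}
The second case of (e) does produce a model with free stabilizers. There $K$ is cyclic, or is virtually a finitely generated subgroup of a free quasi-convex stabilizer. So $K$ is quasi-convex, and it is free by Stallings' theorem on torsion-free virtually free groups.

Task (f) is also legitimate. The normal closure is non-cyclic because centralizers are proper and malnormal. Its set of points with finite orbit is finite and $G$-invariant, hence empty.

Let $(\Gamma,X)$ be the limit. Applying (e) to generators of $G_0$, at arbitrarily late stages, shows that $\Gamma$ is a quotient of $G_0$. It is simple by (f). The set $X$ is infinite by (e), and the action is highly transitive by (c). In particular, distinct points have distinct stabilizers.

Let $\Lambda$ be a proper subgroup, and consider a basic neighborhood
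\[
\mathcal V=\{\Lambda'\leq\Gamma: I\subseteq\Lambda',\ O\cap\Lambda'=\emptyset\}
\]
of $\Lambda$. Lift $I$ and $O$ to some stage, and consider the corresponding task (e). Its first case would give $\la I\ra=\Gamma$, so the second case occurs. At that time $K$ is disjoint from $O$, since this holds in the limit. The two new base points therefore yield two distinct points of $X$ whose stabilizers are in $\mathcal V$.

The proper subgroups form a compact set, since $\Gamma$ is finitely generated, and they all have infinite index. We have shown that this set has no isolated point, so it is a Cantor set. We have also shown that the stabilizers $\Gamma_x\in\HT(\Gamma)$ are dense in it. The set $\HT(\Gamma)$ is $G_\delta$ by \cite[Section~2.2]{GLMS}.

The last assertion follows by the argument of that same section. Given nonempty open sets $U_1,\dots,U_{2k}$ of proper subgroups, choose distinct points $x_i\in X$ with $\Gamma_{x_i}\in U_i$. Some $\gamma$ maps $x_i$ to $x_{i+k}$ for all $i\leq k$, and then $\gamma\cdot U_i$ meets $U_{i+k}$ for all $i\leq k$.
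\end{proof}

\end{document}
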